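# Boundary ramification controls cohomology: Leal's conjecture and the depth of Fargues–Scholze parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Leal's conjecture in every characteristic: the wild ramification of the cohomology of a local system on a semistable scheme is bounded by its logarithmic conductors along the special fibre. By the same method we prove that, for a tamely ramified p-adic group and every p, the depth of a Fargues–Scholze parameter is at most the depth of the representation.

## 1. Results

Throughout, ℓ is a prime different from the residue characteristic p. We write $I^s$ for the upper numbering ramification groups, and $I^{r+}$ for the closure of $\bigcup_{s>r}I^s$.

Let $K$ be a complete discretely valued field with perfect residue field and uniformizer $\pi$. A pair $(X,U)$ over $O_K$ is *strictly semistable* if $X$ is Zariski locally étale over $O_K[T_0,\dots,T_d]/(T_0\cdots T_a-\pi)$, with $U=\{T_0\cdots T_h\ne0\}$ for some $a\le h\le d$.

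**Theorem A.** *Let $(X,U)$ be strictly semistable, with $X$ proper. Let $\mathcal F$ be a lisse $\overline{\mathbb Q}_\ell$-sheaf on $U$, tame along $X_K\setminus U$. Suppose that at each generic point of the special fibre the Abbes–Saito group $G^{r+}_{\log}$ acts trivially on $\mathcal F$. Then $I^{r+}$ acts trivially on $H^*_c(U_{\overline K},\mathcal F)$.*

This is Conjecture 1 of Leal [Le]. She proved it in equal characteristic for rank one sheaves on curves. Hu–Teyssier [HT] (smooth case) and Hu [Hu] (semistable case) proved it over the henselization of a curve in characteristic p. These results do not cover mixed characteristic.

**Theorem B.** *Let $F/\mathbb Q_p$ be finite, and let $G$ be a connected reductive $F$-group that splits over a tame extension. Let $x$ be a point of its building, $r\ge0$, and $J=G(F)_{x,r+}$.*

1. *For $s>r$, the group $I^s$ acts trivially on the compactly supported cohomology of the spaces of one-legged local $G$-shtukas of level $J$, with coefficients in the $\overline{\mathbb F}_\ell$-Satake sheaves.*
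2. *If $\Pi$ is an irreducible smooth representation over $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$ with $\Pi^J\neq0$, its Fargues–Scholze parameter $\phi_\Pi$ is trivial on $I^{r+}$. Hence*
$$\operatorname{depth}(\phi_\Pi)\le\operatorname{depth}(\Pi).$$

The best previous general result I know is due to Cotner–Feng [CF]. They prove equality of depths when p does not divide the order of the Weyl group, using Yu's construction of supercuspidals. For depth zero, see Dat–Lanard [DL] and Fu [Fu]. Li-Huerta [LH] gives an inexplicit bound that is uniform over highly ramified fields. For inner forms of $\mathrm{GL}_n$ and many classical groups, $\phi_\Pi$ has been compared with the classical parameter; see [CF, §1.2].

Theorem B has no hypothesis on p and uses no classification of representations. It includes, for example, every representation of $E_8(\mathbb Q_2)$. The inequality can be strict, already for $\mathrm{SL}_n$ [ABPS], and it fails for wildly ramified tori [MP].

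**Method.** Wewers [We] measures the ramification of the Lubin–Tate covers at the boundary of the disc, where it can be read from congruences. These boundary invariants control the cover in the interior, and they determine the dimension of its cohomology. Theorem A follows a similar boundary-to-interior principle for the Galois action on cohomology.

Section 2 realizes each element of $I^s$ as a loop in a disc of untilts whose radius depends on $s$. The element acts trivially on the cohomology of any space that can be transported over this disc.

- For Theorem A, we transport a cover at the boundary valuations and pass to the interior by the maximum principle. This replaces the monotonicity of the discriminant conductor in [We].
- For Theorem B, we move the leg of a shtuka while preserving congruences at the two ends of the disc on which the shtuka lives.

The congruence arguments draw on Deligne's close fields [De] and Hattori's perfectoid treatment [Ha]. The use of truncated shtukas follows Genestier–Lafforgue [GL], and the matrix presentations follow Gleason [Gl]. Chen–Kamgarpour [CK] studied the analogue of Theorem B for connections.

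## 2. Ramification groups as loops

Assume that the residue field $k$ of $K$ is algebraically closed, and let $C$ be a completed algebraic closure of $K$. Fix $e$ prime to p, and put
$$\varpi=\pi^{1/e},\qquad E=K(\varpi),\qquad \Gamma=\operatorname{Gal}(E/K).$$
Choose $\alpha\in C^\flat$ with $\alpha^\sharp=\varpi$. Let $\Lambda$ be a field of characteristic ℓ. We work with small v-sheaves on perfectoid spaces over $k$ [Sc].

For $S=\operatorname{Spa}(R,R^+)$ put
$$A=A(S)=W(R^+)\widehat\otimes_{W(k)}O_K,\qquad A_E=A[\varpi].$$
Let $\Theta(S)$ be the set of $\tau\in A$ that are a unit times the Teichmüller lift of a pseudo-uniformizer. Put $\xi_\tau=\pi-\tau^e$. Then $A/\xi_\tau$ is the integral ring of an untilt over $E$, with $\varpi\mapsto\tau$. This defines a v-cover $\Theta\to\operatorname{Spd}E$, and
$$\text{the fibre through }\tau\text{ is }\{\tau(1+\xi_\tau n):n\in A\}.\tag{1}$$
Write $\xi_0=\xi_{[\alpha]}$.

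For $s>0$, call $X\to\operatorname{Spd}E$ **$s$-bounded** if $I^s$ acts trivially on $H^*(X_C\times\mathcal T,\Lambda)$ for every small v-sheaf $\mathcal T$ over $k$.

**Lemma 2.1.**

(a) *If $I^s$ acts trivially on the graded pieces of a finite filtration of a $\Lambda[I^s]$-module, it acts trivially on the module.*

(b) *Let $Z\to X$ be a v-cover with $Z\times_XZ\cong Z\times\mathcal T_0$ over $Z$, for some $\mathcal T_0$ over $k$. (We say it has constant fibre $\mathcal T_0$.) If $Z$ is $s$-bounded, so is $X$.*

*Proof.* (a) For some $N$, all $\ell^N$-th powers act trivially. Every element of the pro-p group $I^s$ is such a power.

(b) The terms of the Čech nerve are $Z\times\mathcal T_0^n$. Apply (a) to the descent spectral sequence. ∎

Let $\mathbb B=A\times\operatorname{Spd}C$. This is the affinoid perfectoid polydisc over $C^\flat$ with universal element $y=\sum[y_n]\pi^n$. For $m\ge1$, the element
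$$\tau_y=[\alpha](1+[\alpha]^my)$$
defines a map $\nu_m:\mathbb B\to\operatorname{Spd}E$. Let $\mathbb D$ be the perfectoid closed unit disc over $C^\flat$, with coordinate $\lambda$.

**Proposition 2.2.** *Suppose there is a map $\Phi:X_C\times_C\mathbb B\to X$ that lies over $\nu_m$ and is the projection at $y=0$. Then $X$ is $(m/e)$-bounded.*

*Proof.* Put $s=m/e$ and take $\sigma\in I^s$. The hypothesis passes to $X\times\mathcal T$, so we omit $\mathcal T$. Set
$$\widetilde{\mathbb B}=\mathbb B\times_{\nu_m,\operatorname{Spd}E}\operatorname{Spd}C,$$
viewed over $C$ through $\mathbb B$. It has the $C$-points $b_1=(0,1)$ and $b_\sigma=(0,\sigma)$. The map $X_C\times_C\widetilde{\mathbb B}\to X_C$ induced by $\Phi$ restricts to the identity at $b_1$ and to $\sigma$ at $b_\sigma$.

Since $\widetilde{\mathbb B}$ is qcqs, base change [Sc, 17.6] reduces us to showing that $b_1$ and $b_\sigma$ induce the same map $R\Gamma(\widetilde{\mathbb B},\Lambda)\to\Lambda$. This can be checked on $H^0$. So it suffices to join their images in $\mathbb B\times_{\operatorname{Spd}E}\operatorname{Spd}L$ by a disc, for each finite Galois extension $L/K$ containing $E$.

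Let $\varpi_L$ be a uniformizer of $L$, with Eisenstein polynomial $f$ over $O_K$. Put $\delta=\sigma\varpi_L-\varpi_L$, choose tilts of $\varpi_L$ and $\delta$, and set
$$x_\lambda=[\varpi_L^\flat]+[\lambda][\delta^\flat]\in A(\mathbb D).$$
Modulo $\xi_0$, the element $f(x_\lambda)$ is the polynomial
$$\prod_{\rho\in\operatorname{Gal}(L/K)}(\varpi_L-\rho\varpi_L+\lambda^\sharp\delta).$$
It vanishes at $\lambda^\sharp=0$ and $1$. With $v(\pi)=1$, its Gauss valuation is
$$\sum_\rho\min\{v(\varpi_L-\rho\varpi_L),v(\delta)\}\ge1+s,$$
by [Se, IV §3, Lemma 3] and $\sigma\in I^s$. Lifting coefficients gives
$$f(x_\lambda)=u\xi_0+[\alpha]^{e+m}y',\qquad y'\in[\lambda]([\lambda]-1)A(\mathbb D).$$
Reducing along $R^+\to R^+/R^{\circ\circ}$ gives $f(0)=\bar u\pi$, so $u$ is a unit.

The binomial series defines $y\in A(\mathbb D)$, vanishing at $\lambda=0$ and $1$, with
$$(1+[\alpha]^my)^e=1-[\alpha]^my'/u.$$
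Then $f(x_\lambda)=u\,\xi_{\tau_y}$. Hence $\varpi_L\mapsto x_\lambda$ makes the untilt defined by $\tau_y$ an $L$-algebra. Its two $E$-structures agree at $\lambda=0$, so they agree on the connected space $\mathbb D$. The resulting map $\mathbb D\to\mathbb B\times_{\operatorname{Spd}E}\operatorname{Spd}L$ joins the two points. ∎

## 3. Proof of Theorem A

### Step 1: reductions

We may assume $k$ algebraically closed. Choosing a lattice and using Lemma 2.1(a), we may take coefficients in a finite field $\Lambda$. By Poincaré duality we may use ordinary cohomology.

Let $V\to U$ be the finite étale torsor of bases of $\mathcal F$. It satisfies the same ramification hypotheses. By Hochschild–Serre and Lemma 2.1(a), it suffices to show that $I^s$ acts trivially on $H^*(V_C,\Lambda)$ for each $s>r$. Choose $e$ prime to p and an integer $m$ with
$$m-1>er,\qquad (m+1)/e\le s.$$

Let $M$ be the completed local field of $X_{O_E}$ at a generic point of the special fibre. It has uniformizer $\varpi$. By tame base change and the inclusion $G_M^m\subset G_{M,\log}^{m-1}$ [AS, 3.15], the group $G_M^m$ acts trivially on the geometric points of $V_M$.

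Write the normalization of $O_M$ in $V_M$ as $O_M[X_1,\dots,X_n]/(f_i)$. The definition of $G_M^m$ [AS, §3] gives:

(∗) *Distinct geometric zeros of $(f_i)$ lie in distinct geometric connected components of the tube $\{|X_j|\le1,\ |f_i|\le|\varpi|^m\}$.*

Algebraic and analytic cohomology agree [Hub, 3.8.1]. Since $X$ is proper, a finite Čech spectral sequence reduces us to the following local situation.

Let $\operatorname{Spec}O\subset X_{O_E}$ be the base change of an affine chart. We may assume that $T_i$ is a unit for $i>h$, replacing it locally by $T_i+1$ if necessary. Let $\mathcal X$ be the generic fibre of the formal completion of the chart. We must show that the part $V^\circ$ of $V^{\rm an}$ above $\mathcal X$ is $s$-bounded.

For $N$ prime to p, let $\widetilde{\mathcal X}$ classify an untilt over $E$, an $O_E$-algebra map $\psi:O\to R^{\sharp+}$, and elements $t_1,\dots,t_d\in R^+$ with $(t_i^\sharp)^N=\psi(T_i)$. Then $\widetilde{\mathcal X}_C$ is affinoid perfectoid. Indeed, it arises from the rational subset $|T_1\cdots T_a|\ge|\pi|$ of a perfectoid polydisc by an étale extension of integral rings.

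For suitable $N$, Abhyankar's lemma extends the pullback of $V^\circ$ to a finite étale cover $\widetilde V\to\widetilde{\mathcal X}$. Let $\widetilde V^\circ$ be the locus $t_1\cdots t_d\ne0$. The map $\widetilde V^\circ\to V^\circ$ is a pro-p torsor over a $\mu_N^d$-torsor. (The pro-p torsor is an isomorphism in characteristic p.) Pullback along a pro-p torsor is injective on cohomology, by averaging, and Lemma 2.1(b) applies to $\mu_N^d$. So it suffices to show that $\widetilde V^\circ$ is $s$-bounded.

### Step 2: transport of the base

Take a point $(\psi,t_i)$ of $\widetilde{\mathcal X}_C$ and an element $c\in1+[\alpha]^mA$. Put
$$\xi'=\pi-([\alpha]c)^e,\qquad t_0=\alpha^e/(t_1\cdots t_a)^N\in R^+.$$
There is an equality of $O_E$-algebras
$$A/(\xi',[\alpha]^m)=A/(\xi_0,[\alpha]^m).\tag{2}$$
The assignment
$$T_0\mapsto c^e[t_0],\qquad T_i\mapsto[t_i]^N\quad(i\ge1)$$
satisfies $T_0\cdots T_a=\pi$ in $A/\xi'$, and it agrees with $\psi$ in the ring (2). By étaleness it extends uniquely to a map $\psi_c:O\to A/\xi'$ that agrees with $\psi$ in (2).

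Thus $(\psi_c,t_i)$ is a point of $\widetilde{\mathcal X}$ over the untilt defined by $[\alpha]c$. For $c=1$ it is the original point.

Let $Y=\widetilde V_C\times_C\mathbb B=\operatorname{Spa}(R,R^+)$. Taking $c=1+[\alpha]^m[\lambda]y$ gives a map $Y\times_C\mathbb D\to\widetilde{\mathcal X}$. Let $\mathcal W$ be the pullback of $\widetilde V$ along it. This finite étale cover has a tautological section over $\lambda=0$.

### Step 3: splitting at the boundary

Call a rank one geometric point $z:\operatorname{Spa}C'\to Y$ a *boundary point* if its valuation on $O$ is centred at a generic point of the special fibre. We claim that $\mathcal W_z\to\mathbb D_{C'}$ is then a split cover.

Both $\psi$ and $\psi_c$ extend to the corresponding ring $O_M$, and they still agree in (2). The generators $X_j$ give elements of $A(\mathcal W_z)/\xi'$. Lift them to $A(\mathcal W_z)$ and reduce modulo $\xi_0$. By (2), the resulting functions $x_j$ satisfy
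$$f_i^\psi(x)\equiv0\pmod{\varpi^m}.$$
So they define a continuous map from $|\mathcal W_z|$ to the tube in (∗), base changed along $\psi$.

At $\lambda=0$ this map is the inclusion of the zero set. Hence distinct points above $\lambda=0$ lie in distinct components of $\mathcal W_z$. The disc is connected, so every component has degree one. This proves the claim.

### Step 4: from the boundary to the interior

The spectral norm of $R$ is the supremum over the boundary points. To see this, note that $R^\sharp$ is the completion of a union of finite locally free algebras over the rings $\mathcal O(\mathcal X_C)\langle y_0,\dots,y_n\rangle$. For these rings the assertion holds because the special fibre is reduced. It passes to finite locally free algebras by taking characteristic polynomials, and then to completions and tilts.

Completed perfection does not change finite étale covers, so $\mathcal W$ comes from a finite étale $R\langle\lambda\rangle$-algebra $B$. The section at $\lambda=0$ lifts uniquely to an $R\langle\lambda\rangle$-algebra map $\epsilon:B\to R[[\lambda]]$.

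Let $\beta\in B$ be integral over $R^+\langle\lambda\rangle$, and write $\epsilon(\beta)=\sum\beta_n\lambda^n$. Such elements generate $B$ as a module. At a boundary point $z$, Step 3 shows that this series lies in $C'\langle\lambda\rangle$. It is integral over $O_{C'}\langle\lambda\rangle$, so $|\beta_n(z)|\le1$. Therefore $\|\beta_n\|\le1$ for all $n$.

We can thus evaluate $\epsilon$ at $\lambda=\alpha$. This gives a map $\Phi:Y\to\widetilde V$ over $\nu_{m+1}$. Over $y=0$ the family is constant in $\lambda$, so $\Phi$ is the projection there. Since $\Phi$ preserves the $t_i$, it preserves $\widetilde V^\circ$. Proposition 2.2 completes the proof. ∎

## 4. Proof of Theorem B

Now let $K=\breve F$, with $\pi\in F$, and let $\Lambda=\overline{\mathbb F}_\ell$. Write $\varphi$ for the $q$-Frobenius, where $\mathbb F_q$ is the residue field of $F$. Fix $s>r$.

### 4.1. Group schemes

We use standard Bruhat–Tits theory [KP]. Choose a $\varphi$-stable alcove of the building over $K$ whose closure contains $x$. Let $\mathcal G/O_F$ be its Iwahori group scheme.

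The group $G(K)_{x,r+}$ defines a connected normal $\mathbb F_q$-subgroup $\mathsf N$ of the positive loop group $L^+\mathcal G$. Put $\mathsf Q=L^+\mathcal G/\mathsf N$. Lang's theorem gives $\mathsf Q(\mathbb F_q)=\mathcal G(O_F)/J$.

Since $G$ is tame, the points that become hyperspecial over a tame extension of $K$ are dense in the alcove. Fix $r<s'<s$, and choose such a point $x'$ so near $x$ that $G(K)_{x',s'}\subset G(K)_{x,r+}$. We do not require $x'$ to be fixed by $\varphi$. Choose $e$ prime to p and $m$ such that $x'$ is hyperspecial over $E$ and $s'\le m/e\le s$.

Let $H/O_E$ be the split reductive model at $x'$, with its semilinear $\Gamma$-action. By tame descent, $\mathcal G_{O_K}$ is the neutral component of $(\operatorname{Res}_{O_E/O_K}H)^\Gamma$, and
$$\ker\big(H(O_E)^\Gamma\to H(O_E/\varpi^m)\big)=G(K)_{x',m/e}\subset\mathsf N(k).\tag{3}$$
The corresponding inclusion of perfect group schemes follows, since they are reduced.

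### 4.2. Quoted results

For $\tau\in\Theta(S)$, let $\mathcal Y=\operatorname{Spa}A\setminus\{\pi=\tau=0\}$ and $\mathcal Y_\rho=\{|\tau|\le|\pi|^\rho\ne0\}$.

**(S1)** [SW, §§22.6, 23, 25.1], [FS, IX.3]. Let $b\in G(K)$. A point of $\mathrm{Sht}(b)$ with leg $\xi=\xi_\tau$ consists of:

- a $\mathcal G$-torsor $\mathcal P$ on $\mathcal Y\cap\{\tau\ne0\}$;
- an isomorphism $\varphi^*\mathcal P\dashrightarrow\mathcal P$ away from $\xi=0$, meromorphic there;
- a trivialization $\iota$ on $\mathcal Y_\rho\cap\{\tau\neq0\}$, for $\rho\gg0$, carrying Frobenius to $b\varphi$.

The Frobenius-invariant sections on the completion along $\pi=0$ form a $\mathcal G(O_F)$-torsor. Its quotient by $J$ is $\mathrm{Sht}_J(b)$. The framing $\iota$ trivializes $\varphi^*\mathcal P$ at the leg, and the position of $\mathcal P$ gives an étale map from $\mathrm{Sht}_J(b)$ to the $B_{\rm dR}^+$-Grassmannian.

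**(S2)** We have $\mathcal O(\mathcal Y)=A$ [Ke]. Every $\mathcal G$-torsor on $\mathcal Y$ becomes trivial after a v-cover of $S$ by a product of points [An, 11.5], [Gl, Theorem 2.8]. The case of general $F$ follows from that of $\mathbb Q_p$ by Weil restriction.

**(S3)** [FS, IX.2–IX.5]. Let $\mathcal M$ be the extension by zero to $\mathrm{Bun}_G$ of $\text{c-Ind}_J^{G(F)}\Lambda$. Let $V$ be a representation of the $L$-group, formed with the smallest possible finite Galois group.

- The stalk at $b$ of the Hecke transform $T_V\mathcal M$ is $R\Gamma_c(\mathrm{Sht}_J(b)_C,\mathcal S_V)$, compatibly with inertia. Here $\mathcal S_V$ is the Satake sheaf. Duality conventions do not matter, since we treat all $V$.
- One open subgroup of wild inertia acts trivially on all $T_V\mathcal M$. This also holds over $\mathbb Z_\ell[\sqrt q]$.
- Excursion operators are natural endomorphisms. They act on an irreducible $\Pi$ by evaluating the corresponding invariant function at $\phi_\Pi$.

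### 4.3. Moving a pole

Let $\tau\in\Theta(S)$ and $c\in1+\tau^mA$. Put $\tau'=c\tau$ and
$$\xi=\xi_\tau,\quad \xi'=\xi_{\tau'},\quad \eta=\varpi-\tau,\quad \eta'=\varpi-\tau'.$$
For $a\in A_E$, write $B_a^+$ for the $a$-adic completion of $A_E[1/\tau]$. Thus $B^+_\eta$ is the ring $B^+_{\rm dR}$ of the untilt defined by $\tau$.

**Lemma 4.1.** *Let $P\in H(A_E((z)))$ and $g\in H(A_E[1/\xi])^\Gamma$ satisfy $g\in P(\eta/\tau)H(B_\eta^+)$. There are $\kappa\in H(A_E[[z]])$ and $g'\in H(A_E[1/\xi'])^\Gamma$, functorial in $S$, such that:*

1. $g'\in(\kappa P)(\eta'/\tau')\,H(B^+_{\eta'})$;
2. *$g'$ and $g$ have the same image in $H(A_E[1/\tau]/\varpi^m)$;*
3. $g'\equiv g$ *modulo* $\tau A_E[1/\xi\xi']$;
4. *if $c=1$, then $\kappa=1$ and $g'=g$.*

*Proof.* We first work with a free variable $w$, on which $\Gamma$ acts as it does on $\varpi$. Put
$$z=w-1,\quad z'=w/c-1,\quad f=w^e-1,\quad f'=w^e-c^e.$$

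**Factorization.** Let $\mathcal O_+=\prod_{\zeta^e=1}A_E[[w-\zeta]]$. As $A_E$ is $\tau$-adically complete, this is also the $ff'$-adic completion of $A_E[w]$. Let $\mathcal L$ be the $\tau$-adic completion of $\mathcal O_+[1/f]$. It contains $\mathcal O_+[1/ff']$.

Let $\mathcal O_-\subset\mathcal L$ be the closure of the functions in $A_E[w,1/f]$ that are regular at infinity. Let $\mathfrak m_-$ be its ideal of functions vanishing there. Partial fractions give $\mathcal L=\mathcal O_+\oplus\mathfrak m_-$.

The group $\Gamma$ permutes the factors of $\mathcal O_+$ simply transitively. So $P(z)$ and $P(z')$, placed in the factor $\zeta=1$, extend uniquely to invariant elements
$$\widetilde P\in H(\mathcal O_+[1/f]),\qquad \widetilde P'\in H(\mathcal O_+[1/f']).$$
They are congruent modulo $\tau^m$ in $H(\mathcal L)$. We claim that there are unique $u\in H(\mathcal O_+)$ and $v\in H(\mathcal O_-)$, both congruent to $1$ modulo $\tau^m$, with
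$$v\widetilde P=u\widetilde P',\qquad v(\infty)=1.\tag{4}$$

For existence, lift a solution modulo $\tau^n$ to one step further, using smoothness of $H$. The error lies in $\operatorname{Lie}H\otimes\tau^n\mathcal L/\tau^{n+1}\mathcal L$, and the decomposition of $\mathcal L$ removes it. Uniqueness follows from $\mathcal O_+\cap\mathcal O_-=A_E$. By uniqueness, $u$ and $v$ are $\Gamma$-invariant and functorial.

Embed $H$ in a special linear group. By (4), $v\in H(\mathcal O_+[1/ff'])$. So for large $N$ the matrix $(ff')^N(v-1)$ has no finite poles. Checking modulo each power of $\tau$ gives
$$v=1+\tau^m\frac{\sum_{j<2eN}Q_jw^j}{(ff')^N},\tag{5}$$
where the $Q_j$ are matrices over $A_E$.

**Specialization.** Substitute $w=\varpi/\tau$, so that $ff'$ becomes $\xi\xi'/\tau^{2e}$. Formula (5) becomes
$$v=1+\tau^m\frac{\sum_{j<2eN}Q_j\varpi^j\tau^{2eN-j}}{(\xi\xi')^N}\in H(A_E[1/\xi\xi'])^\Gamma.\tag{6}$$

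The substitution extends to a map $\mathcal O_+\to B^+_{\xi\xi'}$. The element $\widetilde P^{-1}g\in H(B^+_{\xi\xi'}[1/\xi])$ has no pole along $\xi$, by the hypothesis and $\Gamma$-invariance. So it lies in $H(B^+_{\xi\xi'})$, and
$$vg=u\widetilde P'\,(\widetilde P^{-1}g)\in H(B^+_{\xi\xi'}[1/\xi']).\tag{7}$$
The rings $A_E/(\xi\xi')^n$ have no $\tau$-torsion. Hence $vg\in H(A_E[1/\xi'])$.

**Correction at $\varpi=0$.** Expand (5) at $w=0$, where $ff'$ is a unit. After substitution,
$$v\equiv1+\sum_{j<m}q_j\tau^{m-j}\varpi^j\pmod{\varpi^m},$$
with matrices $q_j$ over $A_E$. Every exponent $m-j$ is positive. So $v$ defines an element $\bar v\in H(A_E/\varpi^m)^\Gamma$ congruent to $1$ modulo $\tau$. This is where the level is matched with the ramification index.

We lift $\bar v$ functorially. Since $e$ is prime to p, there are formal coordinates at the identity of $H$ that are eigenvectors for $\Gamma$. Write each coordinate of $\bar v$ as $\sum_{j<m}[a_j]\varpi^j$, and read the same sum in $A_E$. This operation commutes with $\Gamma$ and with multiplication by $e$-th roots of unity. It preserves divisibility by $\tau$, which is a unit times a Teichmüller element. We obtain $d\in H(A_E)^\Gamma$ lifting $\bar v$, with $d\equiv1\pmod\tau$.

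Set $g'=d^{-1}vg$. Let $\kappa$ be the component of $d^{-1}u$ at $\zeta=1$, written as a series in $z'$. Then (7) gives assertion 1, the choice of $d$ gives assertion 2, and (6) gives assertion 3. If $c=1$, then $u=v=d=1$. ∎

### 4.4. Demazure spaces are bounded

Fix a pinning of $H$, with Borel subgroup $B$. Each affine simple reflection $s_i$ has a root homomorphism $\jmath_i:\mathrm{SL}_2\to H$ over $O_E[z^{\pm1}]$. Each length zero element $\omega$ of the extended affine Weyl group has a representative $\dot\omega\in H(O_E[z^{\pm1}])$.

For a word $\underline w=(s_1,\dots,s_n,\omega)$, let $D_{\underline w}\to\operatorname{Spd}E$ classify a point of $\mathrm{Sht}_J(b)$ together with affine flags $\mathcal I_0,\dots,\mathcal I_n$ at the leg, such that:

- $\mathcal I_0$ refines $\varphi^*\mathcal P$;
- $\mathcal I_{i-1}$ and $\mathcal I_i$ have relative position at most $s_i$;
- $\mathcal I_n\omega$ refines $\mathcal P$.

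By (S1), $D_{\underline w}$ is étale over an iterated $\mathbb P^1$-bundle over $H/B$.

**Proposition 4.2.** *$D_{\underline w}$ is $(m/e)$-bounded.*

*Proof.* We pass to a tower of v-covers with constant fibres, sheafifying at each stage.

(i) Choose $\tau\in\Theta$ defining the untilt. By (1), the fibre is $A$.

(ii) Glue $\mathcal P$ along $\iota$ to the trivial torsor on $\mathcal Y_\rho$, and choose a trivialization on $\mathcal Y$. By (S2), this is a v-cover with fibre $\mathcal G(A)$. Let $g$ be the matrix of the inverse Frobenius $\mathcal P\dashrightarrow\varphi^*\mathcal P$. The shtuka and its level structure are now given by
$$g\in\mathcal G(A[1/\xi]),\qquad \iota\in G(\mathcal O(\mathcal Y_\rho)),\qquad j\in\mathsf Q(R),$$
subject to
$$\iota=b\,\varphi(\iota)\,g,\qquad \varphi(j)=\bar gj.\tag{8}$$
Here $\bar g$ is the image of $g$ in $\mathsf Q(R)$.

(iii) Choose $k_0\in H(A_E[[z]])$ whose value at $z=\eta/\tau$ carries the standard flag to $\mathcal I_0$. This is possible locally, since $A_E\to R^{\sharp+}$ is surjective and $H/B$ is proper and covered by affine spaces. The ambiguity is the group of $k$ with $k(0)\in B$ modulo $\eta$. As a sheaf of sets, this group is
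$$\ker\big(H(A_E[[z]])\to H(A_E)\big)\times B(A_E)\times(\eta A_E)^{\dim H/B}.$$
It is constant, because $\eta A_E\cong A_E$.

(iv) Successively choose $p_i\in\mathrm{SL}_2(A_E)$ such that $k_0\jmath_1(p_1)\cdots\jmath_i(p_i)$ carries the standard flag to $\mathcal I_i$. Each step lifts a point of $\mathbb P^1$, which is possible locally. The ambiguity consists of the matrices whose lower left entry lies in $\eta A_E$. This sheaf is isomorphic to $A_E^\times\times A_E^2$.

Call the resulting space $Z$. It classifies tuples $(\tau,g,\iota,j,k_0,p_1,\dots,p_n)$ satisfying (8) and
$$g\in P(\eta/\tau)H(B_\eta^+),\qquad P=k_0\,\jmath_1(p_1)\cdots\jmath_n(p_n)\,\dot\omega.\tag{9}$$
By Lemma 2.1(b), it suffices to treat $Z$.

Given a point of $Z$ and $c\in1+\tau^mA$, apply Lemma 4.1. Assertion 2 and (3) show that $g'g^{-1}\in\mathsf N(R)$. Hence $g'$ lies in the neutral component $\mathcal G(A[1/\xi'])$, and $\bar g'=\bar g$. So the same $j$ is a level structure for $g'$.

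For the framing we use Dwork's iteration. Embed $G$ in a special linear group over $F$, and take $\rho\ge2$. Then $\xi$ and $\xi'$ are units in $\mathcal O(\mathcal Y_\rho)=B^0[1/\pi]$, where the ring $B^0=A\langle\tau/\pi^\rho\rangle$ is $\varphi$-stable. Put
$$g_n=\varphi^{n-1}(g)\cdots\varphi(g)g,$$
define $g_n'$ likewise, and let $h_n=g_n^{-1}g_n'$. Then
$$h_{n+1}-h_n=g_n^{-1}\,\varphi^n(g^{-1}g'-1)\,g_n'.$$
By assertion 3, the entries of this matrix lie in $\tau^{q^n}\pi^{-N(2n+1)}B^0$ for a fixed $N$. Since $\tau\in\pi B^0$, the sequence converges to some $h\in G(\mathcal O(\mathcal Y_\rho))$, and $h=g^{-1}\varphi(h)g'$. Therefore $\iota'=\iota h$ satisfies $\iota'=b\varphi(\iota')g'$.

By assertion 1, the tuple
$$(c\tau,\ g',\ \iota',\ j,\ \kappa k_0,\ p_1,\dots,p_n)$$
satisfies (9), so it is a point of $Z$. It depends functorially on the data, and it is the original point when $c=1$.

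Finally, on $Z_C\times_C\mathbb B$ write $\tau=[\alpha](1+\xi_0n)$, using (1), and take
$$c=\tau_y(1+\xi_{\tau_y}n)/\tau\in1+\tau^mA.$$
The element $c\tau$ defines the same untilt over $E$ as $\tau_y$, and $c=1$ at $y=0$. This gives the map required by Proposition 2.2. ∎

### 4.5. Proof of part 1

The space $D_{\underline w}$ is cohomologically smooth, with dualizing complex a shifted Tate twist. By Proposition 4.2 and Poincaré duality, $I^s$ acts trivially on $H_c^*(D_{\underline w,C},\Lambda)$.

Let $D^\circ_{\underline w}$ be the open locus where consecutive flags differ. Its complement is a finite union of closed subspaces, all of whose intersections are spaces $D_{\underline w'}$ for subwords $\underline w'$. By excision and Lemma 2.1(a), $I^s$ also acts trivially on $H_c^*(D^\circ_{\underline w,C},\Lambda)$.

Next we claim that on each Schubert cell the cohomology sheaves of $\mathcal S_V$ are constant, with trivial action of $\operatorname{Gal}(\overline K/E)$. They are geometrically constant by equivariance.

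To determine the action, use [FS, VI.6.7]: universally locally acyclic sheaves on the local Hecke stacks over $\operatorname{Spd}C$, $\operatorname{Spd}O_C$ and $\operatorname{Spd}k$ form equivalent categories. So $\mathcal S_V$ has a Galois action that is trivial over $k$. Its total cohomology and its stalks along the cells are constant over $\operatorname{Spd}O_C$ [FS, VI.6.5]. Hence this action is trivial on both. The given Galois action is also trivial on the total cohomology, which is $V$. Total cohomology is faithful on the Satake category, so the two actions agree. This proves the claim.

The space of pairs consisting of a shtuka and a flag $\mathcal I_0$ is $\mathrm{Sht}_J(b)\times H/B$, by (S1). Stratify it by the position of $\mathcal P$ relative to $\mathcal I_0$. Only finitely many strata meet the support of $\mathcal S_V$. Each stratum maps to a single Schubert cell. It is isomorphic to $D^\circ_{\underline w}$, where $\underline w$ is a reduced word for the corresponding minimal coset representative.

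By Lemma 2.1(a), $I^s$ therefore acts trivially on $H_c^*((\mathrm{Sht}_J(b)\times H/B)_C,\mathcal S_V)$. This contains $H_c^*(\mathrm{Sht}_J(b)_C,\mathcal S_V)$ as a direct summand. ∎

### 4.6. Proof of part 2

**Coefficients $\overline{\mathbb F}_\ell$.** By (S3), $I^s$ acts on $T_V\mathcal M$ through a finite p-group. By part 1, the summand complementary to the averaging idempotent has zero stalks, so it vanishes. Hence each $\gamma\in I^s$ acts as the identity on $T_V\mathcal M$. It follows that $(\gamma,1)$ acts as the identity on
$$T_{V\boxtimes V^\vee}\mathcal M=T_{V^\vee}T_V\mathcal M.$$

Since $\Pi$ is a quotient of $\text{c-Ind}_J^{G(F)}\Lambda$, the associated excursion operator gives
$$\operatorname{tr}(\phi_\Pi(\gamma)\mid V)=\dim V.$$
Apply this to the exterior powers of a faithful representation. It shows that $\phi_\Pi(\gamma)$ is unipotent. It also has p-power order, so it is trivial.

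**Coefficients $\overline{\mathbb Q}_\ell$.** Let $\mathfrak o$ be the ring of integers of $\mathbb Q_\ell(\sqrt q)$, and let $\mathcal H$ be the Hecke algebra of $J$ over $\mathfrak o$. By (S3) and the preceding trace argument, the parameters of all irreducible representations with $J$-fixed vectors, in either characteristic, are trivial on one open subgroup of $I^s$. Let $\gamma_1,\dots,\gamma_h$ represent its cosets. The number $h$ is a power of p.

Choose a faithful representation $V$ over $\mathfrak o$. The invariant function
$$(g_1,\dots,g_h)\mapsto\det\Big(h^{-1}\sum_iV(g_i)\Big)$$
and the tuple $(\gamma_i)$ define an excursion operator $\varepsilon$ in the centre of $\mathcal H$. On $\Pi^J$ it acts by the determinant of the projector onto $V^{\phi_\Pi(I^s)}$. This scalar is $1$ if $\phi_\Pi(I^s)$ is trivial, and $0$ otherwise.

Irreducible representations in characteristic zero separate the elements of $\mathcal H$, so $\varepsilon$ is an idempotent. Suppose $\varepsilon\ne1$. Since $\mathcal H$ is free over $\mathfrak o$, the idempotent $1-\varepsilon$ remains nonzero in $\mathcal H\otimes\overline{\mathbb F}_\ell$. So $\varepsilon$ kills some simple module of this algebra.

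As $J$ is pro-p, that module is the space of $J$-invariants of an irreducible $\overline{\mathbb F}_\ell$-representation. This contradicts the case already proved. Hence $\varepsilon=1$.

Thus $\phi_\Pi$ is trivial on $I^s$ for every $s>r$. By continuity it is trivial on $I^{r+}$. ∎
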